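\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\pf{{\it Proof:}~}
\newcommand{\ep}{\epsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The eigenvalues of collapsing spaces and the distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of the Fukaya--Cheeger--Colding spectral convergence theorem. Under a lower Ricci curvature bound, with arbitrary collapsing, the Laplace spectrum is Lipschitz continuous up to a logarithm with respect to the measured distortion, uniformly in the index.
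\\[3mm]
Mathematics Subject Classification: 58J50, 53C23, 35P15.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Payne and Weinberger \cite{PW} bounded the first Neumann eigenvalue of a convex domain by reducing it to a weighted ODE. Jerison \cite{Jer} and Choi--Jerison--Kim \cite{CJK} proved that this eigenvalue differs from that of the ODE weighted by the cross-sections by at most a multiple of the width. Wang and Xu \cite{WX} refined the comparison in the plane, and deduced a lower bound with a quadratic width term (see also \cite{ABF}). Hu \cite{Hu1, Hu2} extended it to all eigenvalues, with a quadratic error for each fixed index.

These results give the rate of spectral convergence for the simplest collapse with nonnegative Ricci curvature, that of a convex body to a segment. The general problem goes back to Fukaya \cite{Fukaya}. He proved that the eigenvalues are continuous in the measured Gromov--Hausdorff topology when the sectional curvature is bounded, and conjectured that a lower Ricci bound suffices. Cheeger and Colding \cite{CC} proved the conjecture, and Gigli--Mondino--Savar\'e \cite{GMS} extended it to synthetic Ricci bounds. These proofs argue by compactness. To our knowledge, no rate has been available for general collapsing under a lower Ricci bound.

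We work with $\RCD(-\kappa,N)$ spaces $(X,d,m)$, where $\kappa\geq 0$ and $2\leq N<\infty$. They are always compact and different from a point, and $m$ is a probability measure with full support. The class contains the connected manifolds of dimension at most $N$ with $\mathrm{Ric}\geq-\kappa$ and convex or empty boundary, the convex bodies, and the limits of these. The eigenvalues of $-\Delta$ are $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, with the Neumann condition if there is a boundary.

\begin{definition}\label{def distortion}
Let $\pi$ be a probability measure on $X_0\times X_1$ with marginals $m_0,m_1$. The distortion of this coupling is
\[
\max\big\{|d_0(x_0,y_0)-d_1(x_1,y_1)|:\ (x_0,x_1),(y_0,y_1)\in\supp\pi\big\}.
\]
Its infimum over all couplings is denoted by $\mathrm{dis}(X_0,X_1)$. For $k\geq1$ we put
\[
\ell_k(X)\vcentcolon=(\lambda_k(X)+\kappa)^{-\frac12}.
\]
\end{definition}

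Up to a factor $2$, $\mathrm{dis}$ is the $L^\infty$ Gromov--Wasserstein distance of \cite{Memoli}. It tends to zero along every measured Gromov--Hausdorff convergent sequence in our class (Lemma \ref{lem topology}). For a convex domain and its weighted segment, it is at most the projective width of \cite{WX}.

Our main theorem is the following.

\begin{theorem}\label{thm main}
For $\gamma\in(0,1]$ there is $C=C(N,\gamma)$ such that, if $X_0,X_1$ are $\RCD(-\kappa,N)$ spaces with $\mathrm{dis}(X_0,X_1)<\ep$, then for every $k\geq1$,
\begin{align}
|\ell_k(X_0)-\ell_k(X_1)|\leq C\,\ep\,\log^{1+\gamma}\Big(2+\frac{\ell}{\ep}\Big),
\qquad \ell=\max_{i=0,1}\ell_k(X_i).\label{main ineq}
\end{align}
\end{theorem}

\begin{remark}
The constant does not depend on $k$ or on the diameters. There is no volume bound, and the two spaces may be singular and have different dimensions. In particular $\ell_k(X_0)/\ell_k(X_1)$ is close to $1$ as soon as $\ell/\ep$ is large.

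The power of $\ep$ is optimal. For $[0,1]$ and $[0,1+\ep]$, with $\kappa=0$, the values of $\ell_1$ differ by $\ep/\pi$. For a collapsing example take $X_0=[0,1]$, $X_1=[0,1]\times[0,\ep]$, $1/\ep\in\mathbb N$ and $k=100/\ep$. Then $\ell_k(X_0)=\frac{\ep}{100\pi}$ and $\ell_k(X_1)\geq\frac{\ep}{15\pi}$.
\end{remark}

The same proof compares solutions of elliptic equations at every point.

\begin{theorem}\label{thm resolvent}
For $\gamma\in(0,1]$ there are $C,\kappa_0>0$, depending only on $N$ and $\gamma$, with the following property. Let $\pi$ be a coupling of two $\RCD(-\kappa,N)$ spaces with distortion at most $\ep$. Let $F_i$ be $1$-Lipschitz on $X_i$, with $|F_0(x_0)-F_1(x_1)|\leq\ep$ on $\supp\pi$. If $r>0$, $\kappa r^2\leq\kappa_0$ and $u_i-r^2\Delta_iu_i=F_i$, then
\[
|u_0(x_0)-u_1(x_1)|\leq C\,\ep\,\log^{2+\gamma}\Big(2+\frac r\ep\Big),\qquad\forall (x_0,x_1)\in\supp\pi.
\]
\end{theorem}

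\begin{remark}
Theorem \ref{thm resolvent} gives a rate for the eigenfunctions (Corollary \ref{cor eigenfunction}). It is false without a logarithm, even on a weighted $2$-torus (Lemma \ref{lem example}). We do not know whether (\ref{main ineq}) needs a logarithm. For a convex domain and its own weighted segment, the estimates of \cite{Jer, CJK, Hu2} have none and remain stronger.
\end{remark}

The closest quantitative result that we know for general spaces is due to Burago--Ivanov--Kurylev \cite{BIK}. They proved spectral stability, under perturbations of this kind, for nonlocal operators which average over balls of a fixed radius. Passing from such operators to the Laplacian with a rate requires control of the geometry of small balls. The proofs in \cite{CJK, WX, Hu2} use flat cross-sections. We use neither of these, and no structure theory of limit spaces.

We recover the Dirichlet energy from the Hopf--Lax formula $Q_tf(x)=\min_y\{f(y)+\frac{d(x,y)^2}{2t}\}$. The integral of $Q_tf$ depends only on distances and on the measure, so it changes by $O(\ep)$ from one space to the other. Its time derivative is minus half the energy. Hence time averages of the energy over $[0,t]$ agree up to $O(\ep/t)$. The energy itself changes by $O(t)$ during this time, so this alone gives no more than $\sqrt\ep$.

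The first new point is that these changes nearly cancel between the two spaces. The Laplacian of $Q_tf-f$ has total mass $O(t)$. In Section \ref{sec small Lap} we show that the energies of two such functions differ by at most this mass times the error we are trying to estimate, with the loss of one logarithm.

The second new point is a self-improving inequality. In Section \ref{sec scales} we define a number $S$ which measures the error between the resolvents on all scales at once. Sections \ref{sec HL} and \ref{sec closing} show that, roughly, $S\lesssim \frac\ep t+tS\log\frac1\ep$. We can therefore take $t$ only logarithmically small. The eigenvalues are treated in Section \ref{sec eigenvalue}.

Several ingredients come from earlier work. The link between $Q_t$ and the energy on metric measure spaces is developed in \cite{LV, AGS1}. The upper bound for the Laplacian of $Q_tf$ is the one of Mondino--Semola \cite{MS} and Gigli \cite{Gigli}, and rests on the commutation with the heat flow in \cite{BGL}. The duality argument in Lemma \ref{lem transport} follows the adjoint method for Hamilton--Jacobi equations \cite{LT, Evans}.

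\part{The estimates of resolvents}

From now on $\pi$ is a coupling of two $\RCD(-\kappa,N)$ spaces $X_0,X_1$ with distortion at most $\ep>0$. Constants $C$ depend only on $N$ and $\gamma$.

The compact set $Z=\supp\pi$ projects onto both spaces. Through the projections we regard $d_i$, and all functions on $X_i$, as defined on $Z$. We give $Z$ the metric
\[
d=\max\{d_0,d_1\},\qquad\text{so that}\quad d_i\leq d\leq d_i+\ep.
\]
Open balls in $Z$ and $X_i$ are written $B(z,r)$ and $B_i(z,r)$. Integrals, norms $\|\cdot\|_p$ and the inner product $\la\cdot,\cdot\ra$ refer to $\pi$. We write $\Lip$ for the Lipschitz constant and $\lip$ for the pointwise slope. The Dirichlet form of $X_i$ is $\E_i(f,h)=\int\nabla f\cdot\nabla h\,dm_i$, and $\E_i(f)=\E_i(f,f)$.

\section{The heat flow and the resolvent}

An $\RCD(-\kappa,N)$ space is geodesic. We use the following known facts about such a space, its heat flow $P_t$ and its heat kernel $p_t$.

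\begin{enumerate}
\item[(F1)] (\cite{Sturm}) For $0<r\leq R$, we have $m(B(x,R))\leq(R/r)^Ne^{\sqrt{N\kappa}R}\,m(B(x,r))$.
\item[(F2)] (\cite{JLZ}) $p_t(x,y)\leq C\,m(B(x,\sqrt t))^{-1}\exp\big(-\frac{d(x,y)^2}{5t}+C\kappa t\big)$, with $C=C(N)$.
\item[(F3)] (\cite[Section 6]{AGS2}) The quadratic Wasserstein distance between $p_t(x,\cdot)m$ and $p_t(y,\cdot)m$ is at most $e^{\kappa t}d(x,y)$. For bounded $h$, $\Lip P_th\leq e^{\kappa t}t^{-\frac12}\|h\|_\infty$. For Lipschitz $h$, $(\lip P_th)^2\leq e^{2\kappa t}P_t(|\nabla h|^2)$ at every point.
\item[(F4)] (\cite{Cheeger, LV}, \cite[Section 3]{AGS1}) If $f$ is Lipschitz, then $|\nabla f|=\lip f$ almost everywhere. With $Q_0f=f$, the function $Q_tf(x)$ is Lipschitz in $(t,x)$, and $\partial_tQ_tf=-\frac12|\nabla Q_tf|^2$ for almost every $(t,x)$.
\end{enumerate}

Summing (F2) over annuli of width $\sqrt t$ and using (F1), we get
\begin{align}
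P_t\big(e^{b\,d(x,\cdot)}\big)(x)\leq Ce^{C_0(b^2+\kappa)t},\qquad\forall b\geq0.\label{exp moment}
\end{align}
Here $C_0=C_0(N)\geq1$ is taken larger than the constant in (F2). We fix $a=a(N)\in(0,1)$ and $\kappa_0=\kappa_0(N,\gamma)>0$ such that
\begin{align}
C_0(4a^2+\kappa_0)\leq\frac14,\qquad\sqrt{N\kappa_0}\leq\frac{a\gamma}{500}.\label{choice of a}
\end{align}

\begin{notation}\label{notation transplant}
Let $F$ be $1$-Lipschitz on $Z$. The function $\bar F=\min_{z\in Z}\{F(z)+d_i(\cdot,z)\}$ is $1$-Lipschitz on $X_i$, and $F-\ep\leq\bar F\leq F$. We put $F^{(i)}=\mathrm{sgn}(\bar F)(|\bar F|-\ep)_+$. Then $F^{(i)}$ is $1$-Lipschitz on $X_i$ and $|F^{(i)}-F|\leq2\ep$. It vanishes wherever $F$ does, and it takes values in $[0,1]$ if $F$ does.
\end{notation}

Let $\mathbb E_i$ be the conditional expectation from $L^2(\pi)$ onto $L^2(m_i)$, and let $n=\lceil N\rceil$. We define
\[
R_r^i=(1-r^2\Delta_i)^{-1}\mathbb E_i,\qquad T_r^i=(R_r^i)^n,\qquad D_r=R_r^1-R_r^0.
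\]
These operators are symmetric on $L^2(\pi)$. The first two preserve positivity and constants, so they are contractions on every $L^p(\pi)$.

\begin{lemma}\label{lem resolvent}
Assume $r\geq\ep$ and $\kappa r^2\leq\kappa_0$. Let $U$ be $R_r^i$ or $T_r^i$, let $z\in Z$ and $L\geq0$.
\begin{enumerate}
\item[(a)] $U\big(e^{2a\,d(z,\cdot)/r}\big)(z)\leq C$.
\item[(b)] $\Lip Uh\leq Cr^{-1}\|h\|_\infty$ and $\Lip UF\leq C\Lip F$, for functions $h,F$ on $Z$.
\item[(c)] If $F$ is $1$-Lipschitz on $Z$ and vanishes on $B(z,Lr)$, then $|UF-F|(z)\leq Cre^{-aL}$.
\item[(d)] If $F$ is $1$-Lipschitz on $X_i$ and vanishes on $B_i(z,Lr)$, then $\lip UF(z)\leq Ce^{-aL}$.
\item[(e)] $T_r^ih(z)=\la K,h\ra$, where $K\geq0$ is a function on $X_i$ with
\[
\|K\|_\infty+r\Lip K\leq \frac{C}{m_i(B_i(z,r))}.
\]
\end{enumerate}
The slopes and Lipschitz constants of $Uh$, $UF$ and $K$ are taken in $X_i$.
\end{lemma}

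\pf By scaling, let $r=1$. Then $U=\int_0^\infty\omega(t)P_t\mathbb E_i\,dt$, where $\omega(t)=e^{-t}$ or $\frac{t^{n-1}e^{-t}}{(n-1)!}$. Since $d\leq d_i+1$, (a) follows from (\ref{exp moment}) and (\ref{choice of a}). In (c) we have $|F-F(z)|\leq Ce^{-aL}e^{2a\,d(z,\cdot)}$, so (a) applies.

In (d), (F3) and (\ref{exp moment}) give $\lip P_tF\leq Ce^{t/2}e^{-aL}$ on $B_i(z,1)$. We integrate this along geodesics from $z$, and then in $t$. The first part of (b) follows from (F3). For the second, normalize $\Lip F=1$, apply (d) with $L=0$ to $F^{(i)}$, and apply the first part to $F-F^{(i)}$.

Finally $K=\int\omega(t)p_t(z,\cdot)dt$, and $p_t(z,\cdot)=P_{t/2}\,p_{t/2}(z,\cdot)$. By (F1)--(F3),
\[
\|p_t(z,\cdot)\|_\infty+\Lip p_t(z,\cdot)\leq\frac{C(1+t^{-\frac{N+1}2})e^{t/2}}{m_i(B_i(z,1))}.
\]
Since $n>\frac{N+1}{2}$, this gives (e). \qed

\medskip

Let $0<s\leq r$ and $q=s^2/r^2$. The resolvent identity reads $R_r^i=R_s^i\big((1-q)R_r^i+q\big)$. It implies
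\begin{align}
s\,\partial_sR_s^i=-2R_s^i(1-R_s^i)\label{deri of R}
\end{align}
in the operator norm of every $L^p(\pi)$. Subtracting the resolvent identities for $i=0,1$ gives
\begin{align}
D_rF=(1-q)R_s^1D_rF+D_sF_s,\qquad F_s\vcentcolon=(1-q)R_r^0F+qF.\label{two scales}
\end{align}
The inverse of $1-(1-q)R_s^1$ is $1+\frac{1-q}qR_r^1$. Therefore
\begin{align}
D_rF=D_sF_s+\frac{1-q}{q}R_r^1D_sF_s.\label{two scales solved}
\end{align}

\section{The error terms on different scales}\label{sec scales}

\begin{definition}\label{def S}
Fix $\rho\geq\ep$ with $\kappa\rho^2\leq\kappa_0$. We define
\[
J=2+\log\frac\rho\ep,\qquad S=\ep+\sup\|T_r^iD_rF\|_\infty,\qquad M=\ep+\sup\|D_rF\|_\infty.
\]
The suprema are over $r\in[\ep,\rho]$, $i\in\{0,1\}$ and all $1$-Lipschitz functions $F$ on $Z$.
\end{definition}

By Lemma \ref{lem resolvent} (c) with $L=0$, we have $S\leq M\leq C\rho<\infty$. The definition is symmetric in the two spaces. Under rescaling, $S$ and $M$ behave as lengths and $J$ is unchanged.

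\begin{lemma}\label{lem M by S}
We have $M\leq CJS$.
\end{lemma}

\pf Let $v=D_rF$ with $r,F$ as in Definition \ref{def S}, and let $\ep\leq s\leq r$. By Lemma \ref{lem resolvent} (b), $v$ and $F_s$ are $C$-Lipschitz. From (\ref{deri of R}) and (\ref{two scales}),
\[
s\,\partial_sT_s^1v=-2nT_s^1(1-R_s^1)v=-2n\big(T_s^1D_sF_s-qR_s^1T_s^1v\big).
\]
Hence $\|s\,\partial_sT_s^1v\|_\infty\leq CS+2n\frac{s^2}{r^2}\|T_s^1v\|_\infty$. Also $\|T_r^1v\|_\infty\leq S$. Gronwall's inequality, from $s=r$ down to $s=\ep$, gives $\|T_\ep^1v\|_\infty\leq CJS$. Finally,
\[
\|v-T^1_\ep v\|_\infty\leq n\|v-R_\ep^1v\|_\infty\leq C\ep
\]
by Lemma \ref{lem resolvent} (c). \qed

\medskip

\textbf{Until the end of Section \ref{sec HL} we assume $\ep\leq1\leq\rho$, and write $R^i,T^i,D$ for the operators with $r=1$.} Thus $\kappa\leq\kappa_0$ and $e^{-J}\leq\ep$.

The next lemma says that distant data contribute only a small fraction of $M$.

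\begin{lemma}\label{lem far}
Let $L\geq12/a$. If $F$ is $1$-Lipschitz on $Z$ and vanishes on $B(z,L)$, then
\[
|DF(z)|\leq C\ep+CJ^2e^{-aL/6}M.
\]
\end{lemma}

\pf If $\ep\geq1/J$, Lemma \ref{lem resolvent} (c) gives $|DF(z)|\leq Ce^{-aL}\leq CJe^{-aL}M$. So assume $s\vcentcolon=1/J>\ep$. At the cost of $C\ep$ we replace $F$ by $F^{(0)}$, which vanishes on $B_0(z,L-1)$.

Take $r=1$ in (\ref{two scales}). Then $F_s$ is a $C$-Lipschitz function on $X_0$. By Lemma \ref{lem resolvent} (d), its slope is at most $Ce^{-aL/4}$ on $B_0(z,\frac{2L}3)$. Hence its restriction to $B_0(z,\frac L3)$ extends to a function $F'$ on $X_0$ with $\Lip F'\leq Ce^{-aL/4}$. We apply the definition of $M$ to $F'$, and Lemma \ref{lem resolvent} (c) on the scale $s$ to $F_s-F'$. This gives
\[
|D_sF_s|\leq CMe^{-aL/4}+Ce^{-aLJ/6}\leq CMe^{-aL/6}\qquad\text{on }B(z,\tfrac L6).
\]
The last step uses $\frac{aLJ}6\geq\frac{aL}6+J$ and $e^{-J}\leq M$. On the rest of $Z$ we have $|D_sF_s|\leq CM$. The lemma now follows from (\ref{two scales solved}), with $q=J^{-2}$, and Lemma \ref{lem resolvent} (a). \qed

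\part{The comparison of energies}

\section{The functions with small Laplacian}\label{sec small Lap}

For $u_i$ in the domain of $\Delta_i$, we define
\[
\W(u_1,u_0)=\la\Delta_1u_1,u_0\ra-\la u_1,\Delta_0u_0\ra.
\]
If $h_i\in L^2(m_i)$, then $s^2\Delta_iR_s^ih_i=R_s^ih_i-h_i$. Therefore
\begin{align}
\W(R_s^1h_1,R_s^0h_0)=s^{-2}\la h_1,D_sh_0\ra.\label{W and D}
\end{align}

\begin{lemma}\label{lem small Lap}
Let $\varphi_i$ be $1$-Lipschitz on $X_i$, with $\|\varphi_1-\varphi_0\|_\infty\leq M$. Assume that for $i=0,1$,
\[
\|\varphi_i\|_1\leq A,\qquad|\E_i(\varphi_i,h)|\leq A\|h\|_\infty\quad\text{for all Lipschitz $h$ on $X_i$}.
\]
Then $|\E_1(\varphi_1)-\E_0(\varphi_0)|\leq CAM$.
\end{lemma}

\pf \textbf{Step (1)}. For $s\in[\ep,1]$, put
\[
\sigma_i=s^{-2}(1-R_s^i)\varphi_i,\qquad u_i=R_s^iT_s^i\varphi_i,\qquad w(s)=\W(u_1,u_0).
\]
For bounded $h$ we have $\la\sigma_i,h\ra=\E_i(\varphi_i,R_s^ih)$. Hence $\|\sigma_i\|_1\leq A$, and $\|\Delta_iu_i\|_1=\|T_s^i\sigma_i\|_1\leq A$.

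When $s=\ep$, we have $\|u_i-\varphi_i\|_\infty\leq C\ep$. So $u_0,u_1,\varphi_0,\varphi_1$ are uniformly within $CM$ of each other, and
\[
\la\Delta_1u_1,u_0\ra=\la\Delta_1u_1,\varphi_1\ra+O(AM)=-\E_1(\varphi_1,u_1)+O(AM)=-\E_1(\varphi_1)+O(AM).
\]
The same holds with the indices exchanged. Thus
\[
w(\ep)=\E_0(\varphi_0)-\E_1(\varphi_1)+O(AM).
\]

\textbf{Step (2)}. The functions $T_s^i\varphi_i$ are $C$-Lipschitz. By (\ref{W and D}),
\[
|w(1)|=|\la\varphi_1,T^1DT^0\varphi_0\ra|\leq CAS.
\]
By (\ref{deri of R}), $s\,\partial_su_i=-2(n+1)s^2R_s^iT_s^i\sigma_i$. By the spectral theorem this also holds in the graph norm of $\Delta_i$. Using (\ref{W and D}) again,
\[
s\,w'(s)=-2(n+1)\Big\{\la\sigma_1,T_s^1D_sT_s^0\varphi_0\ra+\la\sigma_0,T_s^0D_sT_s^1\varphi_1\ra\Big\}.
\]
So $|s\,w'(s)|\leq CAS$, and $|w(\ep)|\leq CAS\,(1+\log\frac1\ep)$. Together with Step (1), this gives
\[
|\E_1(\varphi_1)-\E_0(\varphi_0)|\leq CA(M+JS).
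\]

\textbf{Step (3)}. The proofs of Lemma \ref{lem far} and of Steps (1) and (2) use only that $M\geq\ep$ and that $M$ is an upper bound for the norms $\|D_rF\|_\infty$ in Definition \ref{def S}. They remain valid if $M$ is increased. In the statement of this lemma and in the rest of the paper, we therefore replace $M$ by $\max\{M,JS\}$. By Lemma \ref{lem M by S},
\begin{align}
JS\leq M\leq CJS.\label{M and S}
\end{align}
With this convention the lemma follows from Step (2). \qed

\section{The Hopf--Lax flows on two spaces}\label{sec HL}

In this section $g$ is a $1$-Lipschitz function on $Z$ which vanishes outside a ball $B(z_*,L)$. We put
\begin{align}
G=\exp\big(-a\,(d(z_*,\cdot)-L)_+\big),\qquad V=\int G.\label{def of V}
\end{align}
We also define
\[
g_i=g^{(i)},\qquad f_i=R^ig_i,\qquad b_i=\Delta_if_i=f_i-g_i,\qquad v=f_1-f_0.
\]
By Notation \ref{notation transplant} and Lemma \ref{lem resolvent} (c), (d), we have on $Z$
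\begin{align}
|g_i-g|\leq2\ep G,\qquad|b_i|+\lip b_i+\lip f_i\leq CG,\qquad|v|\leq M+4\ep\leq5M.\label{basic bounds}
\end{align}
Between points at bounded distance, $G$ changes by a bounded factor. Integrating along geodesics of $X_i$, we see that $f_i$ and $b_i$ change by at most $CG\,d_i$ between such points.

Let $Q_t^i$ be the Hopf--Lax operator of $X_i$. For $0<t\leq1$ we put
\[
\varphi_i(t)=Q_t^if_i-f_i.
\]

\begin{lemma}\label{lem HL}
We have $|\varphi_i(t)|\leq CtG^2$ and $\lip Q_t^if_i\leq CG$. For every Lipschitz $h$ on $X_i$,
\begin{align}
|\E_i(\varphi_i(t),h)|\leq CtV\|h\|_\infty.\label{mass of Lap}
\end{align}
\end{lemma}

\pf We omit the index $i$, and distances are taken in $X_i$. Let $y$ be a minimizer for $Q_tf(x)$, at distance $\delta$ from $x$. From $\frac{\delta^2}{2t}\leq f(x)-f(y)$ we get first $\delta\leq C$, and then $\delta\leq CtG$. This gives the bound on $\varphi$. It also gives the bound on the slope, since the minimizer of one point is a competitor for any nearby point.

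For all $x',y'$ we have $Q_tf(x')\leq f(y')+\frac{d_i(x',y')^2}{2t}$. Integrate this against an optimal coupling of $p_\tau(x,\cdot)m$ and $p_\tau(y,\cdot)m$. By (F3),
\[
P_\tau Q_tf(x)\leq P_\tau f(y)+e^{2\kappa\tau}\frac{\delta^2}{2t}.
\]
As $\tau\to0$, $\tau^{-1}(P_\tau f-f)$ converges uniformly to the Lipschitz function $b$. Hence, uniformly in $x$,
\[
\frac{P_\tau\varphi-\varphi}{\tau}(x)\leq b(y)-b(x)+\frac{\kappa\delta^2}{t}+o(1)\leq CtG^2+o(1).
\]
The left side has integral zero. So its $L^1$ norm is at most $CtV+o(1)$. We multiply by $h$, integrate, and let $\tau\to0$ to get (\ref{mass of Lap}). \qed

\begin{lemma}\label{lem transport}
There is $t_0=t_0(N,\gamma)\in(0,1]$ such that for $0<t\leq t_0$,
\begin{align}
\|\varphi_1(t)-\varphi_0(t)\|_\infty&\leq CM,\label{transport 0}\\
|\la b_1,\varphi_1(t)\ra-\la b_0,\varphi_0(t)\ra|&\leq C(\ep+tM)V,\label{transport 1}\\
\int\big(\varphi_1(t)-\varphi_0(t)\big)&\leq t\la v,b_0\ra+C(\ep+t^2M)V.\label{transport 2}
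\end{align}
\end{lemma}

\pf \textbf{Step (1)}. If $d_0(z,z')\leq\ep$, then $|v(z)-v(z')|\leq C\ep G(z)$. Take a Lipschitz partition of unity $\{\chi_j\}$ on $X_0$, subordinate to finitely many balls $B_0(z_j,\ep)$. Put
\[
\tilde v=\sum_jv(z_j)\chi_j,\qquad\tilde f=f_0+\tilde v.
\]
These are Lipschitz functions on $X_0$, with $|\tilde v|\leq5M$ and $|\tilde v-v|=|\tilde f-f_1|\leq C\ep G$. We claim that
\begin{align}
Q_t^1f_1\leq Q_t^0\tilde f+C\ep G\qquad\text{on }Z.\label{Q compare}
\end{align}

Fix $z\in Z$. Choose $z'\in Z$ lying over a minimizer for $Q_t^0\tilde f(z)$, and let $\delta=d_0(z,z')$ and $G=G(z)$. We have $\frac{\delta^2}{2t}\leq\tilde f(z)-\tilde f(z')\leq C(\delta+\ep)$, so $\delta\leq C$. Then the same inequality improves to $\frac{\delta^2}{2t}\leq CG(\delta+\ep)$. Hence $\delta\leq C(tG+\ep)$.

If $tG\geq\ep$, then $\frac{\ep(2\delta+\ep)}{2t}\leq C\ep G$, and
\[
Q_t^1f_1(z)\leq f_1(z')+\frac{(\delta+\ep)^2}{2t}\leq\tilde f(z')+\frac{\delta^2}{2t}+C\ep G.
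\]
If $tG<\ep$, then $\delta\leq C\ep$, and $Q_t^1f_1(z)\leq f_1(z)\leq\tilde f(z')+C\ep G$. In both cases (\ref{Q compare}) holds.

Put $u_s=Q_s^0\tilde f-Q_s^0f_0$. Then $u_0=\tilde v$ and $|u_s|\leq5M$. From (\ref{Q compare}),
\begin{align}
\varphi_1(t)-\varphi_0(t)\leq u_t-u_0+C\ep G.\label{phi by u}
\end{align}
This inequality and the one with the two spaces exchanged give (\ref{transport 0}).

\textbf{Step (2)}. By (F4), almost everywhere,
\[
\partial_su_s=-\nabla Q_s^0f_0\cdot\nabla u_s-\tfrac12|\nabla u_s|^2\leq-\nabla Q_s^0f_0\cdot\nabla u_s.
\]
Let $\psi_s\geq0$ be a function on $X_0$, Lipschitz in $(s,x)$. Since $Q_s^0f_0=f_0+\varphi_0(s)$, the Leibniz rule gives, for almost every $s$,
\begin{align}
\frac{d}{ds}\int u_s\psi_s\leq\int u_s\big(\partial_s\psi_s+b_0\psi_s+\nabla Q_s^0f_0\cdot\nabla\psi_s\big)-\E_0(\varphi_0(s),u_s\psi_s).\label{adjoint}
\end{align}

First let $\psi_s=\psi$ be independent of $s$, with $0\leq\psi\leq1$ and $\Lip\psi\leq1$. By (\ref{basic bounds}) and Lemma \ref{lem HL}, the right side of (\ref{adjoint}) is at most $CMV$. With (\ref{phi by u}) we get
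\[
\la\psi,\varphi_1(t)-\varphi_0(t)\ra\leq C(\ep+tM)V.
\]
Exchange the two spaces and use $\psi^{(1)}$ in place of $\psi$. Since $|\psi^{(1)}-\psi|\leq2\ep$ and $\|\varphi_i(t)\|_1\leq CtV$, the same bound holds for the absolute value. We apply it to small multiples of the positive and negative parts of $b_0$. Also $|b_1-b_0|\leq CM$, so $|\la b_1-b_0,\varphi_1(t)\ra|\leq CtMV$. This proves (\ref{transport 1}).

\textbf{Step (3)}. By (\ref{basic bounds}) we can fix $t_0$ with $t_0\|b_i\|_\infty\leq1$. Then $\psi_s=1+(t-s)b_0$ takes values in $[0,2]$ for $0\leq s\leq t$. For this choice the bracket in (\ref{adjoint}) equals
\[
(t-s)\big(b_0^2+\nabla Q_s^0f_0\cdot\nabla b_0\big)=O(tG^2).
\]
By (\ref{mass of Lap}), the right side of (\ref{adjoint}) is now at most $CtMV$. Integration in $s$ gives
\[
\int(u_t-u_0)\leq t\la\tilde v,b_0\ra+Ct^2MV.
\]
Since $|\tilde v-v|\leq C\ep G$, (\ref{transport 2}) follows from (\ref{phi by u}). \qed

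\begin{prop}\label{prop core}
Let $g,g'$ be $1$-Lipschitz on $Z$ and vanish outside $B(z_*,L)$, and let $V$ be given by (\ref{def of V}). Then
\[
|\la g,Dg'\ra|\leq C\Big(\frac\ep t+tM\Big)V,\qquad\forall t\in(0,t_0].
\]
\end{prop}

\pf \textbf{Step (1)}. Since $D$ is symmetric, by polarization we may assume $g'=g$. Put $W=\W(f_1,f_0)$. By (\ref{W and D}), $W=\la g_1,Dg_0\ra$. Lemma \ref{lem resolvent} (c) gives $\|Dg\|_\infty+\|Dg_0\|_\infty\leq C$. Hence, by (\ref{basic bounds}),
\[
|W-\la g,Dg\ra|=|\la g_1-g,Dg_0\ra+\la Dg,g_0-g\ra|\leq C\ep V.
\]
So it suffices to bound $|W|$. From $\E_i(f_i)=-\la f_i,b_i\ra$ and $W=\la b_1,f_0\ra-\la f_1,b_0\ra$, we have
\begin{align}
\E_0(f_0)-\E_1(f_1)=W+\la v,b_0+b_1\ra.\label{energy and W}
\end{align}

\textbf{Step (2)}. By (F4),
\begin{align*}
\int\varphi_i(t)&=-\frac12\int_0^t\E_i\big(f_i+\varphi_i(s)\big)ds\\
&=-\frac t2\E_i(f_i)+\int_0^t\Big\{\la b_i,\varphi_i(s)\ra-\frac12\E_i(\varphi_i(s))\Big\}ds.
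\end{align*}
By Lemma \ref{lem HL} and (\ref{transport 0}), Lemma \ref{lem small Lap} applies to $C^{-1}\varphi_i(s)$ with $A=CsV$. Thus
\[
|\E_1(\varphi_1(s))-\E_0(\varphi_0(s))|\leq CsMV.
\]
We subtract the identities for $i=0,1$, and use (\ref{transport 1}) and (\ref{energy and W}):
\[
\int\big(\varphi_1(t)-\varphi_0(t)\big)\geq\frac t2\big(W+\la v,b_0+b_1\ra\big)-Ct(\ep+tM)V.
\]
Comparing with (\ref{transport 2}), we obtain
\[
W+\la v,b_1-b_0\ra\leq C\Big(\frac\ep t+tM\Big)V.
\]
Now $b_1-b_0=v-(g_1-g_0)$, so $\la v,b_1-b_0\ra\geq-\frac14\|g_1-g_0\|_2^2\geq-4\ep^2V$. This gives the upper bound for $W$. Exchanging the two spaces changes the sign of $W$, and gives the lower bound. \qed

\part{The comparison of spectra}

\section{The self-improving inequality}\label{sec closing}

\begin{prop}\label{prop closing}
For every $\rho\geq\ep$ with $\kappa\rho^2\leq\kappa_0$, we have
\[
S\leq C\ep J^{1+\gamma},\qquad M\leq C\ep J^{2+\gamma}.
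\]
\end{prop}

\pf \textbf{Step (1)}. Fix $r\in[\ep,\rho]$, $i\in\{0,1\}$, $z_*\in Z$ and a $1$-Lipschitz $F$ on $Z$. We estimate $T_r^iD_rF(z_*)$. After rescaling, $r=1$. Since $D$ annihilates constants, we may assume $F(z_*)=0$. Write $T^iDF(z_*)=\la K,DF\ra$ as in Lemma \ref{lem resolvent} (e).

Let $L\geq12/a$, and put
\[
\chi=\min\Big\{1,\Big(2-\frac{d(z_*,\cdot)}L\Big)_+\Big\},\qquad
\hat F=\mathrm{sgn}(F)\min\big\{|F|,(6L-d(z_*,\cdot))_+\big\}.
\]
Then $\hat F$ is $1$-Lipschitz. It equals $F$ on $B(z_*,3L)$ and vanishes outside $B(z_*,6L)$. We split
\[
\la K,DF\ra=\la(1-\chi)K,DF\ra+\la\chi K,D(F-\hat F)\ra+\la\chi K,D\hat F\ra.
\]

By Lemma \ref{lem resolvent} (a), the first term is $O(e^{-2aL}M)$. If $\chi(z)\neq0$, then $F-\hat F$ vanishes on $B(z,L)$. Since $\int K=1$, Lemma \ref{lem far} bounds the second term by $C\ep+CJ^2e^{-aL/6}M$.

For the third term we use Proposition \ref{prop core} on $B(z_*,6L)$. We have $\Lip(\chi K)\leq C/m_i(B_i(z_*,1))$. By (F1) and $\sqrt{N\kappa_0}\leq a/2$,
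\[
V\leq\sum_{j\geq0}e^{-aj}\,m_i\big(B_i(z_*,6L+j+1)\big)\leq CL^Ne^{6\sqrt{N\kappa_0}L}\,m_i(B_i(z_*,1)).
\]
So the third term is bounded by $CL^Ne^{6\sqrt{N\kappa_0}L}(\frac\ep t+tM)$.

\textbf{Step (2)}. These bounds are homogeneous of degree one in $(\ep,M)$, so they hold on the original scale. We take the supremum over $r,i,z_*,F$ and use (\ref{M and S}). For all $L\geq12/a$ and $t\in(0,t_0]$, we get
\begin{align}
S\leq C\ep+C_1J^3e^{-aL/6}S+CL^Ne^{6\sqrt{N\kappa_0}L}\Big(\frac\ep t+tJS\Big),\label{self improving}
\end{align}
where $C_1=C_1(N,\gamma)\geq1$.

Choose $L=\frac6a\log(4C_1J^3)$. Then the second term is $S/4$. By (\ref{choice of a}), $e^{6\sqrt{N\kappa_0}L}\leq CJ^{\gamma/4}$, and also $L^N\leq CJ^{\gamma/4}$. Hence the last term in (\ref{self improving}) is at most $C_2J^{\gamma/2}(\frac\ep t+tJS)$. Choose
\[
t=\min\Big\{t_0,\frac1{4C_2}\Big\}\,J^{-1-\frac\gamma2}.
\]
Then $S\leq\frac S2+C\ep J^{1+\gamma}$. Since $S$ is finite, the first estimate follows. The second follows from (\ref{M and S}). \qed

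\medskip

\noindent{\it Proof of Theorem \ref{thm resolvent}:}~If $r<\ep$, then (\ref{exp moment}) gives $|u_i-F_i|\leq Cr$, and the conclusion follows. If $r\geq\ep$, we write $u_1-u_0=D_rF_0+R_r^1(F_1-F_0)$ and apply Proposition \ref{prop closing} with $\rho=r$. \qed

\section{The rates for eigenvalues and eigenfunctions}\label{sec eigenvalue}

\noindent{\it Proof of Theorem \ref{thm main}:}~\textbf{Step (1)}. Choose a coupling with distortion at most $\ep$. By symmetry we assume $\lambda\vcentcolon=\lambda_k(X_0)\leq\lambda'\vcentcolon=\lambda_k(X_1)$. Then $\ell=\ell_k(X_0)\geq\ell'\vcentcolon=\ell_k(X_1)$. Put $r=\sqrt{\kappa_0}\,\ell$, so that $r^2(\lambda+\kappa)=\kappa_0$. If $r<\ep$, then $\ell\leq C\ep$ and (\ref{main ineq}) holds. Otherwise we take $\rho=r$ in Definition \ref{def S}.

By Lemma \ref{lem resolvent} (b), the operator $T_r^0D_rT_r^0$ has norm at most $CS/r$ on $L^\infty(\pi)$. It is symmetric, so by duality and interpolation the same bound holds on $L^2(\pi)$.

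Let $f$ lie in the span of the eigenfunctions of $X_0$ with indices $0,\dots,k$. Then $f=T_r^0h$ with $\|h\|_2\leq(1+\kappa_0)^n\|f\|_2$. Therefore
\[
\la f,R_r^1f\ra=\la f,R_r^0f\ra+\la h,T_r^0D_rT_r^0h\ra\geq\Big(\frac1{1+r^2\lambda}-\frac{CS}r\Big)\|f\|_2^2.
\]

\textbf{Step (2)}. The operator $R_r^1$ is compact and nonnegative on $L^2(\pi)$. Its nonzero eigenvalues are $(1+r^2\lambda_j(X_1))^{-1}$, $j\geq0$. By the max--min principle,
\[
\frac{CS}r\geq\frac1{1+r^2\lambda}-\frac1{1+r^2\lambda'}=\frac{r^2(\lambda'-\lambda)}{(1+r^2\lambda)(1+r^2\lambda')}.
\]
Here $r^2(\lambda'-\lambda)=\kappa_0\big((\ell/\ell')^2-1\big)$, $1+r^2\lambda\leq2$ and $1+r^2\lambda'\leq2(\ell/\ell')^2$. Hence
\[
\frac{CS}r\geq\frac{\kappa_0}4\Big(1-\frac{\ell'^2}{\ell^2}\Big)\geq\frac{\kappa_0}4\cdot\frac{\ell-\ell'}\ell.
\]
So $\ell-\ell'\leq CS$. Since $J\leq C\log(2+\frac\ell\ep)$, Proposition \ref{prop closing} gives (\ref{main ineq}). \qed

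\begin{corollary}\label{cor eigenfunction}
Let $-\Delta_0u=\lambda u$ with $\lambda>0$, let $\ell=(\lambda+\kappa)^{-\frac12}$ and $\theta\in(0,1]$. Let $\Pi$ be the orthogonal projection of $L^2(\pi)$ onto the span of the eigenfunctions of $X_1$ whose eigenvalues are within $\theta\ell^{-2}$ of $\lambda$. Then
\[
\|u-\Pi u\|_2\leq\frac C\theta\cdot\frac\ep\ell\,\log^{2+\gamma}\Big(2+\frac\ell\ep\Big)\,\|u\|_\infty.
\]
\end{corollary}

\pf Put $r=\sqrt{\kappa_0}\,\ell$ and $\mu=(1+r^2\lambda)^{-1}\geq\frac12$. If $r<\ep$ the claim is trivial. Otherwise $R_r^0u=\mu u$ gives $\Lip u\leq C\|u\|_\infty/r$. Hence
\[
\|(R_r^1-\mu)u\|_2=\|D_ru\|_2\leq CM\|u\|_\infty/r,
\]
where $\rho=r$. On the kernel of $\Pi$, the spectrum of $R_r^1$ is at distance at least $\theta/C$ from $\mu$. The claim follows from Proposition \ref{prop closing}. \qed

\appendix

\section{The distortion and the logarithm}

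\begin{lemma}\label{lem topology}
Let $X_0,X_1$ be $\RCD(-\kappa,N)$ spaces of diameter at most $\bar D$, isometrically embedded in one metric space. If their Hausdorff distance and the Prokhorov distance of $m_0,m_1$ are both less than $\delta\leq1$, then
\[
\mathrm{dis}(X_0,X_1)\leq C(N,\kappa,\bar D)\,\delta^{\frac1N}.
\]
\end{lemma}

\pf By (F1) we can choose $\eta=C(N,\kappa,\bar D)\delta^{1/N}\geq\delta$ so that every ball of radius $\eta$ in $X_0$ has measure at least $\delta$. Let $A\subseteq X_0$ be closed and nonempty, and write $A^s$ for its closed $s$-neighborhood.

If $X_0\subseteq A^{2\eta}$, then $m_1(A^{4\eta})=1$. Otherwise, since $X_0$ is connected, some point of $X_0$ is at distance $2\eta$ from $A$. The ball of radius $\eta$ around it lies in $A^{3\eta}\setminus A$, so
\[
m_0(A)+\delta\leq m_0(A^{3\eta})\leq m_1(A^{4\eta})+\delta.
\]
In both cases $m_0(A)\leq m_1(A^{4\eta})$. By Strassen's theorem \cite{Strassen}, there is a coupling supported on pairs at distance at most $4\eta$. Its distortion is at most $8\eta$. \qed

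\begin{lemma}\label{lem example}
The factor $\log^{2+\gamma}(2+\frac r\ep)$ in Theorem \ref{thm resolvent} cannot be replaced by $o(\log\frac r\ep)$.
\end{lemma}

\pf \textbf{Step (1)}. Let $X_0$ be the flat torus $\mathbb R^2/(2\pi\mathbb Z)^2$, with polar coordinates $(p,\vartheta)$ near the origin. Let $\ep$ be small and $\delta=\ep^{1/3}$. Take a smooth function $\chi$ with values in $[0,1]$, supported in $[\delta,1]$, equal to $1$ on $[2\delta,\frac12]$, and with $p|\chi'|+p^2|\chi''|\leq C$. Let $X_1$ be the same torus with the measure $(1+w)m_0$, where
\[
w=\ep\,\chi(p)\,\frac{\cos\vartheta}p.
\]
We have $|w|\leq\ep^{2/3}$, $|\nabla w|\leq C\ep^{1/3}$ and $|\nabla^2w|\leq C$. So both spaces are $\RCD(-\kappa,3)$, with $\kappa$ independent of $\ep$.

The map $(p,\vartheta)\mapsto(p,\vartheta+\ep\chi(p)p^{-1}\sin\vartheta)$ has Jacobian $1+w$, so it pushes $m_1$ to $m_0$. It fixes the origin and moves points by at most $\ep$. Its graph gives a coupling with distortion at most $2\ep$.

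\textbf{Step (2)}. Fix $r$ with $\kappa r^2\leq\kappa_0$, and take $F_0=F_1=\sin x_1$. Then $u_0=\frac{\sin x_1}{1+r^2}$, and $v=u_1-u_0$ solves
\[
(r^{-2}-\Delta)v=\nabla\log(1+w)\cdot\nabla u_1.
\]
The Green function $\Gamma$ of $r^{-2}-\Delta$ satisfies $|\Gamma|\leq C(1+|\log p|)$ and $\nabla\Gamma=-\frac{x}{2\pi p^2}+O(1)$ near its pole, where constants may now depend on $r$. Hence $\|\nabla v\|_\infty\leq C\ep^{1/3}(1+\|\nabla v\|_\infty)$, and so $\|\nabla v\|_\infty\leq C\ep^{1/3}$. Also $\int|\Gamma||\nabla w|\,dx\leq C\ep\log^2\frac1\ep$. Therefore
\begin{align*}
v(0)&=\int\Gamma\,\nabla w\cdot\nabla u_0\,dx+o(\ep)=-\int w\,(\nabla\Gamma\cdot\nabla u_0+\Gamma\Delta u_0)\,dx+o(\ep)\\
&=\frac1{2\pi(1+r^2)}\int w\,\frac{\cos\vartheta}p\,dx+O(\ep)=\frac{\ep\log\frac1\ep}{6(1+r^2)}+O(\ep).
\end{align*}
This proves the lemma. \qed

\end{document}
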